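\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{example}[Theorem]{Example}
\newcommand{\zz}{\mathbb Z}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\cT}{\mathcal T}
\numberwithin{equation}{section}

\begin{document}
\title{Surface subgroups of Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an algorithm which decides whether an arbitrary Artin group contains the fundamental group of a closed hyperbolic surface. This settles a problem of Gordon, Long and Reid. We also show that if an Artin group has no such subgroup, then each of its finitely generated subgroups is free or contains $\zz^2$. After the ends of odd edges are suitably merged, the right-angled Artin subgroup of Jankiewicz and Schreve detects which case occurs.
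\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $V$, in which each edge $st$ has a label $m_{st}\ge2$. The \emph{Artin group} $A_\Gamma$ is generated by $V$, with one relation
\[\underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\]
for each edge. We call an edge \emph{large} if its label is at least $3$. A graph $\Lambda$ without large edges defines a right-angled Artin group (RAAG), which we denote by $R_\Lambda$. A \emph{surface subgroup} is a subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least $2$. Gordon, Long and Reid \cite{glr} asked which Artin groups have one.

Most earlier work concerns RAAGs. A \emph{hole} is an induced cycle of length at least $5$, an \emph{antihole} is an induced copy of the complement of such a cycle, and a graph with neither is \emph{weakly chordal}. Holes give surface subgroups by Servatius--Droms--Servatius \cite{sds}, and so do antiholes by Kim \cite{kim1}. Crisp, Sageev and Sapir \cite{css} found weakly chordal examples and settled all graphs with at most $8$ vertices. Chordal and chordal bipartite graphs give no surface subgroups \cite{css,kim2}. Sapir \cite{sapir} asked for an algorithm in the right-angled case; see \cite{koberda} for a recent mention of the problem.

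Jankiewicz and Schreve \cite{js} made the main progress beyond RAAGs. Call $\Gamma$ \emph{thin} if each of its triangles has at least two edges labeled $2$. They proved that $A_\Gamma$ has a surface subgroup if $\Gamma$ is not thin \cite[Section 7]{js}. If $\Gamma$ is thin, let $\Gamma_\oslash$ be obtained by replacing each large edge $e=st$ with a path $s,z_e,t$. The new vertex $z_e$ is also joined to the common neighbors of $s$ and $t$, and to $z_{e'}$ when both ends of $e'$ are such neighbors. They proved that $R_{\Gamma_\oslash}$ embeds in $A_\Gamma$ \cite[Thm 1.1]{js}, and they left the characterization of Artin groups with surface subgroups open.

\subsection{Results}

\begin{Theorem}\label{t:dich}
For every Artin group $A$, exactly one of the following holds.
\begin{enumerate}
\item $A$ has a surface subgroup.
\item Every finitely generated subgroup of $A$ is free or contains $\zz^2$.
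\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{t:alg}
There is an algorithm which, given a labeled graph $\Gamma$, decides whether $A_\Gamma$ has a surface subgroup.
\end{Theorem}

Both follow from a precise criterion. An end $t$ of a large edge $st$ is a \emph{leaf} if all its other neighbors are adjacent to $s$. We call $\Gamma$ \emph{reduced} if it is thin, $\Gamma_\oslash$ has no hole, and every edge with an odd label has a leaf. Proposition \ref{p:reduce} brings us to this case. A \emph{scheme} is a combinatorial plan for assembling a surface, defined in Section \ref{s:schemes}.

\begin{Theorem}\label{t:main}
If $\Gamma$ is reduced, the following are equivalent.
\begin{enumerate}
\item $A_\Gamma$ has a surface subgroup.
\item $A_\Gamma$ has a finitely generated subgroup which is not free and contains no $\zz^2$.
\item $\Gamma_\oslash$ is not weakly chordal, or it has a finite scheme.
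\item $R_{\Gamma_\oslash}$ has a surface subgroup.
\end{enumerate}
\end{Theorem}

\subsection{Applications}
The first application answers \cite[Problem 1.9]{css}, which was posed for RAAGs.

\begin{corollary}\label{c:hyp}
In an Artin group without surface subgroups, every hyperbolic subgroup is free.
\end{corollary}

In dimension two the criterion can be read off the graph.

\begin{corollary}\label{c:two}
A $2$-dimensional Artin group $A_\Gamma$ has no surface subgroup if and only if $\Gamma$ has no triangle, no hole, and no cycle containing a large edge.
\end{corollary}

\subsection{Outlines of the proofs}
The work lies in the implications $(2)\Rightarrow(3)\Rightarrow(4)$ of Theorem \ref{t:main}. Suppose $H\le A_\Gamma$ is one-ended and contains no $\zz^2$. We do not embed $H$ in a RAAG. Instead we find a subgraph $\Delta$ of the extension graph of $\Gamma_\oslash$ in which every separating set supports a nontrivial element of $H$. Large edges are controlled by an Euler number obstruction in the dihedral Artin groups.

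A subgroup of a direct product which contains no $\zz^2$ embeds in one of the factors, as is used throughout \cite{css,kim2}. Combining this with Hayward's theorem on weakly chordal graphs, we find subgroups of $H$ which embed in two commuting factors at once. We then show that each of these leads to further ones, and a scheme records the resulting pattern. Conversely, a scheme tells us how to glue surfaces with boundary, each of which embeds in two commuting factors, into a closed surface whose group embeds in the RAAG.

\subsection{Organization of the paper}
Section \ref{s:back} contains background. Section \ref{s:schemes} defines schemes, and Section \ref{s:surf} turns them into surfaces. Section \ref{s:sep} constructs $\Delta$, and Section \ref{s:find} extracts a scheme from it. The main results are deduced in Section \ref{s:app}.

\section{Artin groups and weakly chordal graphs}\label{s:back}

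Let $X$ be a set of vertices in a graph. We write $N(X)$ for the vertices outside $X$ with a neighbor in $X$, and $X^\perp$ for those adjacent to all of $X$. Put $N[X]=X\cup N(X)$ and $X^*=X\cup X^\perp$. We say that $X$ \emph{sees} $Y$ if $Y\subseteq N(X)$, and that a vertex of $Y^\perp$ \emph{dominates} $Y$. Sets $X,Y$ are \emph{orthogonal} if $X\subseteq Y^\perp$, and \emph{apart} if $X\cap N[Y]=\emptyset$.

The \emph{factors} of $X$ are the components of the complement graph on $X$. A set with one factor is \emph{irreducible}, and an irreducible set is \emph{nonabelian} if it has at least two vertices. In a Cayley graph, the edge $(x,xv)$ has \emph{type} $v$ and \emph{label} $xvx^{-1}$.

\subsection{Right-angled Artin groups}
The \emph{extension graph} $\Lambda^e$ has the conjugates of vertices of $\Lambda$ as its vertices, and distinct commuting elements are adjacent. Kim and Koberda \cite{kk} proved that suitable powers of the vertices of a finite induced subgraph $\Theta$ of $\Lambda^e$ generate $R_\Theta$. They also proved that $\Lambda^e$ has a hole if and only if $\Lambda$ is not weakly chordal. An antihole $\Theta$ in $\Lambda^e$ would put $\Theta^e$, and hence a hole, in $\Lambda^e$. So $\Lambda^e$ is weakly chordal when $\Lambda$ is.

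We use the following facts about parabolic subgroups \cite[Section 3]{am}. Every subset $Y$ of $R_\Lambda$ lies in a smallest parabolic subgroup $\Pc(Y)=gR_Xg^{-1}$. We call $X\subseteq\Lambda$ the \emph{type} of $Y$. The normalizer of $R_X$ is $R_{X^*}$, centralizers of vertices are parabolic, and
\begin{equation}\label{e:par}
gR_Xg^{-1}\subseteq R_{X'}\quad\Longrightarrow\quad X\subseteq X'\ \text{ and }\ g\in R_{X'}R_{X^*}.
\end{equation}
Thus a proper inclusion of parabolic subgroups enlarges the type, and $\Pc(Y)$ is the closure of a finite subset of $Y$. For $Y\subseteq\Lambda^e$, the group $\Pc(Y)$ is the direct product of the closures of the factors of $Y$, and their types are the factors of the type of $Y$.

\begin{lemma}\label{l:letters}
Form $\Lambda'$ from $\Lambda$ by adding finitely many vertices, each assigned a nonabelian irreducible subset of $\Lambda$ as its type. Give $v\in\Lambda$ the type $\{v\}$, and join two vertices when their types are orthogonal. Then $R_{\Lambda'}$ embeds in $R_\Lambda$.
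\end{lemma}

\begin{proof}
Add the vertices one at a time. For type $X$, take a walk $v_0,\dots,v_k$ in the complement graph on $X$ which visits all of $X$. The word $v_k^{-1}\cdots v_1^{-1}v_0v_1\cdots v_k$ is reduced, so the generators commuting with it are exactly those dominating $X$. Now apply \cite{kk}.
\end{proof}

\subsection{Weakly chordal graphs}
Hayward \cite[Thm 1]{hayward} proved that if a minimal cutset of a finite weakly chordal graph is irreducible, then each complementary component contains a vertex dominating it. In the next two lemmas $\Lambda$ is weakly chordal and all sets lie in $\Lambda^e$.

\begin{lemma}\label{l:hay}
Suppose that an irreducible set $F$ is seen by connected sets $E,E'$ which are apart. Then $E$ contains a vertex dominating $F$, and every vertex in $\Pc(F)$ lies in $N(E)\cap N(E')$.
\end{lemma}

\begin{proof}
Apply Hayward's theorem to a finite irreducible subset of $F$ with the same closure, together with finite connected subsets of $E$ and $E'$ which see it. We get $v\in E$ and $v'\in E'$ which centralize $\Pc(F)$. As $v$ and $v'$ do not commute, each vertex in $\Pc(F)$ is adjacent to both.
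\end{proof}

\begin{lemma}\label{l:helly}
Let $F$ be finite, irreducible and nonabelian, and let $\{E_i\}$ be connected sets which are pairwise apart and disjoint from $F$. If each nonadjacent pair in $F$ is seen by some $E_i$, then some $E_i$ sees $F$.
\end{lemma}

\begin{proof}
We induct on $|F|\ge3$, and suppose that no $E_i$ sees $F$. Choose $p,q$ at maximal distance in the complement graph on $F$. Then $F-p$ and $F-q$ are irreducible, so they are seen by distinct sets $E_1$ and $E_2$.

If $p$ and $q$ are adjacent, then $E_1$ and $E_2\cup\{p\}$ are apart and both see $F-p$. So some $x_1\in E_1$ dominates $F-p$, and likewise some $x_2\in E_2$ dominates $F-q$. Together with a geodesic from $p$ to $q$ in the complement graph, these form an antihole.

Otherwise $F$ has no edges. For a third vertex $r$, some $E_3$ sees $F-r$. Shortest paths through $E_1,E_2,E_3$ joining the pairs in $\{p,q,r\}$ form a hole.
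\end{proof}

\subsection{Large edges}\label{ss:large}
Let $\Gamma$ be thin. Subsets $X\subseteq V$ generate Artin subgroups $A_X$, and $A_X\cap A_{X'}=A_{X\cap X'}$ \cite{lek}. Let $e=st$ be a large edge, let $C$ be the set of common neighbors of $s$ and $t$, and put $D=A_{\{s,t\}}$. We also write $z_e$ for the positive generator of the center of $D$. This defines a surjection $\phi\colon R_{\Gamma_\oslash}\to A_\Gamma$.

The conjugates of $s$ and $t$ in $D$ are the \emph{lines} of $D$. The group $D/\langle z_e\rangle$ is the fundamental group of an orientable hyperbolic orbifold of finite area. This is a sphere with one cusp and cone points of orders $2$ and $m_{st}$ when $m_{st}$ is odd, and a sphere with two cusps and one cone point of order $m_{st}/2$ otherwise. The lines are the positively oriented loops around the cusps. In particular, nontrivial powers of distinct lines do not commute, and the centralizer of $s$ in $D$ is $\langle s\rangle\times\langle z_e\rangle$.

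Suppose that $\Gamma_\oslash$ has no hole. Then every path from $s$ to $t$ in $\Gamma-e$ meets $C$, since otherwise $z_e$ would lie on a hole. So $V=V_1\cup V_2$ with $V_1\cap V_2=C$, $s\in V_1$, $t\in V_2$, and
\begin{equation}\label{e:split}
A_\Gamma=A_{V_1}*_{\langle s\rangle\times A_C}(D\times A_C)*_{\langle t\rangle\times A_C}A_{V_2}.
\end{equation}
By induction $A_\Gamma$ is torsion-free. If $e$ is odd and $t$ is its chosen leaf, we take $V_2=C\cup\{t\}$ and omit the last factor.

Let $\cT_e$ be the Bass--Serre tree. Its vertices are cosets, called \emph{slabs} if they are cosets of $D\times A_C$ and \emph{sides} otherwise. A slab $y$ determines conjugates $D_y$ of $D$ and $C_y$ of $A_C$. Each edge at $y$ is fixed by exactly one line of $D_y$, and two edges with the same line differ by a power of the center.

Let $\Gamma'$ be obtained from $\Gamma$ by subdividing only $e$. It is thin, it has one large edge fewer, and $\Gamma'_\oslash=\Gamma_\oslash$. It is reduced if $\Gamma$ is.

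\begin{Prop}\label{p:reduce}
There is an algorithm which, given $\Gamma$, either certifies that $A_\Gamma$ has a surface subgroup or returns a reduced graph defining an isomorphic group.
\end{Prop}

\begin{proof}
If $\Gamma$ is not thin or $\Gamma_\oslash$ has a hole, there is a surface subgroup by \cite{js,sds}. Otherwise let $st$ be an odd edge without a leaf, with $\deg t\le\deg s$. The Garside element of $D$ commutes with $A_C$ and conjugates $t$ to $s$. Conjugating $A_{V_2}$ by it in \eqref{e:split} shows that the group is unchanged if the edges from $t$ to $V_2-C$ are moved to $s$. This is a twist in the sense of \cite{bmmn}. It increases the sum of the squares of the degrees, so repeating these steps terminates.
\end{proof}

\section{Schemes}\label{s:schemes}

Let $\Lambda$ be a graph with $n$ vertices, and put $N=n+1$. A scheme will consist of \emph{nodes} and \emph{links}.

A node $y$ carries two orthogonal nonabelian irreducible sets $T_y,T_y'\subseteq\Lambda$. Put $Z_y=(T_y\cup T'_y)^*$. Each node is declared \emph{ordinary} or \emph{matched}. Every node is the source of a \emph{front link}, with \emph{carrier} $T_y'$ and \emph{guard} $T_y$. An ordinary node is also the source of a \emph{back link}, with carrier $T_y$ and guard $T'_y$.

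A link from $y$ with carrier $U$ has a \emph{content} $K$, where $U\subseteq K\subseteq Z_y$ and $K$ meets the guard. It also has a list of \emph{stations}, and some \emph{marks} located at these stations. There are three kinds of link.
\begin{itemize}
\item A \emph{cone} has no target. It specifies a vertex $v\in K^\perp$. Its stations are $K^\perp,\{v\}$, and its mark is $\{v\}$, at the last station.
\item A \emph{match} has a matched target $y'$ with $T_{y'}=U$, and $K=U\cup\{r\}$ for some $r\in T'_{y'}$. Its stations are $K^\perp,Z_{y'}$, and its mark is $T'_{y'}$, at the last station.
\item A \emph{tower} has an ordinary target $y'$. It specifies sets
\[K=W_0,\ W_1,\ \dots,\ W_k=T_{y'}\cup T'_{y'},\qquad 1\le k\le n^2.\]
For $j\ge1$ we require that $W_{j-1}\subseteq W_j^*$, and that each factor of $W_j$ is nonabelian and meets $W_{j-1}$. We also require that $U$ is not a factor of every $W_j$. The stations are $K^\perp,W_1^\perp,\dots,W_k^\perp,Z_{y'}$. For each $j\geq 1$ one factor $F_j$ of $W_j$ is a mark, located at $W_j^\perp$, and $F_k=T'_{y'}$.
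\end{itemize}

The \emph{ray} of a link $e$ is the sequence $e=e_1,e_2,\dots$ in which $e_{i+1}$ is the front link of the target $y_i$ of $e_i$. List the stations of these links in order, preceded by $Z_y$ for the source $y$ of $e$. The guard of $e$ is located at this first station.

If the ray has more than $N$ links, then $e$ also specifies an \emph{anchor}. For some $2\le i\le N$, this is either a nonabelian factor of a station $W_j^\perp$ of $e_i$, located there, or the set $T_{y_i}$, located at $Z_{y_i}$. The \emph{beacons} of $e$ are its anchor and the marks of $e_1,\dots,e_N$, as far as these exist.

Two located sets $F,F'$ are \emph{joined} if there is a sequence of vertices from $F$ to $F'$ in which consecutive terms do not commute, and whose intermediate terms are taken, in order, from the stations strictly between $F$ and $F'$. A station may be used several times or not at all.

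\begin{definition}
A \emph{scheme} is such a system of nodes and links, possibly infinite, in which every node can be reached from one ordinary node and the following hold.
\begin{enumerate}
\item[(S1)] The guard of each link is joined to each of its beacons.
\item[(S2)] At an ordinary node $y$, each beacon of the back link is joined to each beacon of the front link. Here the two rays are put together at $Z_y$.
\item[(S3)] The anchor of $e$ is joined to each beacon of $e_{N+1}$.
\end{enumerate}
\end{definition}

\begin{example}
Let $\Lambda$ be the complement of the path $1,\dots,6$. Take one node, with $T=\{1,2\}$ and $T'=\{5,6\}$. Its back link is a cone with $K=\{1,2,6\}$ and $v=4$. Its front link is a cone with $K=\{1,5,6\}$ and $v=3$. The conditions say that the pairs $45$, $23$ and $34$ do not commute. This recovers the example $P_2(6)$ of \cite{css}.
\end{example}

\begin{lemma}\label{l:finite}
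If $\Lambda$ has a scheme, then it has one whose number of nodes is bounded by a computable function of $n$. So the existence of a scheme is decidable.
\end{lemma}

\begin{proof}
The \emph{profile} of a node consists of its own data and the data of the first $2N+1$ links on the rays of its links. The number of possible profiles has a computable bound. Choose one node for each profile that occurs, and redirect each link to the chosen node with the same profile as its target. By induction along rays, profiles are unchanged. Conditions (S1)--(S3) depend only on profiles. Finally, keep the nodes which can be reached from one ordinary node.
\end{proof}

\section{From schemes to surfaces}\label{s:surf}

\begin{Theorem}\label{t:surf}
If $\Lambda$ has a finite scheme, then $R_\Lambda$ has a surface subgroup.
\end{Theorem}

We first arrange that each matched node is the target of exactly one link. If some matched nodes form a cycle, discard everything else. Otherwise give each match leaving an ordinary node its own copy of the string of matched nodes that follows, and discard the originals. Next, pass to a finite cover of the graph of nodes and links with girth greater than $20N$. These changes preserve (S1)--(S3), which is all we use.

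\subsection{Words}
We work in a group $R_{\Lambda'}$ from Lemma \ref{l:letters}, and introduce its \emph{new letters} as we go.

Consider the sets $K^\perp$ and $W_j^\perp$ of each link, and $(T_y\cup T'_y)^\perp$ for each node. For each factor $F$ of each of these, choose a \emph{connector}. This is a new letter of type $F$ if $F$ is nonabelian, and it is $v^{2\cdot3^i}$ if $F=\{v\}$, with a different $i\geq 0$ each time. Let $\kappa_0$, $\kappa_j$ and $\kappa_y$ be the respective products of connectors. Fix an even integer $M$ larger than the sum of all the exponents $2\cdot3^i$.

The incoming and outgoing links at $y$ are its \emph{ports}. The front link is the \emph{front port}, and the others are \emph{back ports}. Each of $T_y,T'_y$ has one \emph{free} port. This is the link that it carries, except that for $T_y$ at a matched node it is the incoming link. The other ports at $y$ are its \emph{slots}.

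Group the carrier of each match with the set $T_{y'}$ of its target. This divides the occurrences of the sets $T_y,T'_y$ into \emph{runs}, each with one or two members. The slots of a run are those of its members. Each run will get a word $w$, in letters whose types lie inside its set.

The word of a link with carrier $U$ and content $K$ is
\[\omega=w_U\prod_{F\neq U}x_F^2 .\]
Here $w_U$ is the word of the run of the carrier, and $F$ ranges over the other factors of $K$. The element $x_F$ is a new letter of type $F$ if $F$ is nonabelian, and is $v^M$ if $F=\{v\}$.

For a tower, take a new letter $\beta_F$ of type $F$ for each factor $F$ of each $W_j$, and let $\beta_j$ be the product of those for $W_j$. Put $\omega_0=\omega$ and $\omega_j=[\omega_{j-1},\beta_j]$. Write a superscript $F$ for the component of a word in the factor $F$. The components in $W_j^\perp$ cancel, so
\[\omega_j=\prod_{F\text{ a factor of }W_j}[\omega_{j-1}^F,\beta_F].\]

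Let $p$ be a slot of a run with set $F$. If $p$ is an incoming tower, put $u_p=\omega_k^F$, a commutator. Otherwise put $u_p=\omega^F$, a square. Add at least two dummy slots to each run, with $u_p$ the square of a new letter of type $F$. Do this so that the number of slots, with incoming towers counted twice, is the same for all runs. Take a new \emph{slot letter} $\tau_p$ of type $F$ for each slot, and put
\[w=\prod_p\tau_pu_p\tau_p^{-1}.\]
This is not circular. The word $u_p$ involves some $w_U$ only if $U$ lies in every $W_j$ of a tower, and then $|U|<|F|$.

A new letter reaches another node only along links whose words contain it, and for the same reason it travels along at most $N$ links. The girth assumption gives the following.
\begin{itemize}
\item[($*$)] If a new letter is introduced near a link, on one side of it, and is not in the word of that link, then it does not occur within $4N$ links on the other side.
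\end{itemize}

\subsection{The surface}
We describe homomorphisms from fundamental groupoids to $R_{\Lambda'}$, with a base point on each boundary circle, by saying what paths \emph{read}.

Fix a node $y$ and $F\in\{T_y,T'_y\}$. Take a sphere with one boundary circle reading the word $w$ of the run of $F$, and one circle reading $u_p$ for each slot $p$ of the run. The first circle is joined to the others by disjoint arcs reading $\tau_p$. Cap off the circles of those slots which do not belong to $y$. For a square use a M\"obius band whose core reads the square root. For a commutator use a one-holed torus whose standard curves read $\omega_{k-1}^F$ and $\beta_F$.

The two choices of $F$ give nonorientable surfaces with the same Euler characteristic and one boundary circle for each port at $y$. Identify them with a single surface $\Sigma_y$, respecting the oriented boundary circles.

We let $\Sigma_y$ read a third thing, in letters whose types lie in $(T_y\cup T_y')^\perp$. The circle of an outgoing link reads the remaining components of its word, and the other circles read $1$. Disjoint arcs from one back port to the other ports read $1$, except that the arc to the front port reads $\kappa_y$. This is possible because the remaining components are squares, which two crosscaps can absorb. The three readings commute, and we take their product. The circle of each port now reads $\omega$, or $\omega_k$ for an incoming tower.

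For a tower, let $P_0$ be a circle reading $\omega_0$. Form $P_j$ from a pair of pants by attaching two copies of $P_{j-1}$ along circles reading $\omega_{j-1}$. Arcs from the third circle to these two read $\kappa_j$ and $\beta_j\kappa_j$, so the third circle reads $\omega_j$. Thus $P_k$ has one circle reading $\omega_k$ and $2^k$ \emph{outer} circles reading $\omega$.

Take $2^{n^2}$ copies of each $\Sigma_y$. For each tower into $y$, attach $P_k$ to $2^{n^2-k}$ of the copies, and cap off the others with one-holed tori as above. Call the resulting surfaces \emph{pieces}. Now glue the pieces together.
\begin{itemize}
\item For a tower, glue the copies of the source circle to the outer circles.
\item For a match, glue them to the copies of the target circle.
\item For a cone, glue them to each other in pairs.
\end{itemize}
Crossing the glued circle reads $\kappa_0$ in the first two cases and $\kappa_0v\kappa_0^{-1}$ in the third. These elements commute with $\omega$. Let $\Sigma$ be a component of the result. It is a closed surface of negative Euler characteristic, and it suffices to show that $\pi_1\Sigma\to R_{\Lambda'}$ is injective.

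An essential arc in a piece is \emph{straight} if it joins a back port to the front port. Otherwise it is \emph{turning}. An element \emph{involves} a letter if every word representing it contains that letter.

\begin{lemma}\label{l:piece}
The group of each piece injects. Let $\alpha$ be a turning arc.
\begin{enumerate}
\item If $\alpha$ can be homotoped into a copy of $P_j$, with $j$ minimal, then it involves $\beta_{F_j}$.
\item Otherwise, $\alpha$ involves a slot letter of the run of $T'_y$ if its ends are on back ports, and a slot letter of the run of $T_y$ if they are on the front port.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a factor of $W_j$, and kill all letters not occurring in $\omega_j^F$. We claim that $\pi_1P_j$ then injects. It is the free product of two copies of $\pi_1P_{j-1}$, whose images are conjugate by $\beta_F$. The first copy injects, by induction applied to a factor of $W_{j-1}$ inside $F$. Its image avoids $\beta_F$ by ($*$), and $\beta_F$ commutes with no surviving letter. This proves the claim. The normal form in this free product gives (1).

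For $F\in\{T_y,T'_y\}$, kill all letters not occurring in the word of its run. The group of the piece is the free product of the groups of the circles, caps and towers at the slots. Each of these injects into the subgroup generated by the letters other than the $\tau_p$, and is then conjugated by its own $\tau_p$. The $\tau_p$ generate a free factor of the group on the surviving letters. This gives injectivity and (2).
\end{proof}

\subsection{Injectivity}
We use an exact form of Behrstock's inequality \cite{behrstock}. For $a\in(\Lambda')^e$, let $h_a(x)$ be the signed number of edges labeled $a$ on a path from $1$ to $x$. If $b$ does not commute with $a$, then $h_a$ has a constant value $h_a(b)$ on the edges labeled $b$. If $h_b(x)\ne h_b(a)$, then a hyperplane labeled $b$ separates $x$ from all hyperplanes labeled $a$, and so $h_a(x)=h_a(b)$. Suppose that
\begin{equation}\label{e:chain}
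[a_i,a_{i+1}]\neq1\qquad\text{and}\qquad h_{a_i}(a_{i-1})\ne h_{a_i}(a_{i+1})\qquad\text{for all }i.
\end{equation}
By downward induction on $i$, we have $h_{a_i}(x)=h_{a_i}(a_{i+1})$ whenever $x$ is on an edge labeled $a_l$ and $i<l$. So the $a_i$ are distinct.

\begin{proof}[Proof of Theorem \ref{t:surf}]
Let $\gamma$ be a loop in $\Sigma$ which cannot be freely homotoped into a piece. Write it as a concatenation of essential arcs in pieces, repeat it periodically, and consider the path it reads in the Cayley graph. We will find infinitely many labels on this path satisfying \eqref{e:chain}. This is impossible if $\gamma$ reads $1$.

\emph{Witnesses.} Each turning arc has a letter given by Lemma \ref{l:piece}, and each crossing of a cone has its letter $v$. Call these letters witnesses. Their types are marks or guards of the adjacent links.

Between two consecutive witnesses, the path follows an initial part of one ray, or of the two rays at an ordinary node. If there are no witnesses, it follows an infinite ray. On each such part of a ray, add further witnesses for the anchors of $e_1,e_{N+1},e_{2N+1},\dots$, using the anchor of $e_i$ only if the part includes $e_{i+N}$. The witness for an anchor is its connector or, for $T_y$, its slot letter at the front port. By (S1)--(S3), the types of consecutive witnesses are now joined.

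The \emph{block} of a witness other than a cone is its arc. For an anchor $T_y$ at a matched node, it also includes the adjacent arc across the match. The blocks are disjoint. Each block involves its witness; for anchors the exponent sum is $\pm1$. So the block has an edge of that letter whose label $a$ has nonzero signed count in the block. For a cone, take the edge of $v$ and its label. This defines the sequence $a_i$.

\emph{Consecutive labels do not commute.} Let their witnesses have types $F,F'$. The claim is clear if a vertex of $F$ fails to commute with a vertex of $F'$, so suppose otherwise.

Let $\pi$ be the quotient map which kills all new letters except connectors and slot letters, and imposes $v^M=1$ for $v\in\Lambda$. Its target is a graph product of cyclic groups, and it kills the group of every piece. Let $G_F$ be generated by the images of the letters whose types are contained in $F$ or orthogonal to $F$. The subpath between our two edges reads an element $g$ with $\pi(g)\in G_F\,u\,G_{F'}$. Here $u$ is a product of connectors and slot letters which contains one, up to inversion, for each factor of each station strictly between $F$ and $F'$, in order. No new letter occurs twice in $u$, and by the choice of exponents no powers of a vertex $v$ cancel.

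Choose a joining sequence passing through as few factors of stations as possible. Its first such factor is neither contained in $F$ nor orthogonal to $F$, and likewise for the last factor and $F'$. So the reduced form of $u$ has a sequence of syllables, consecutive ones not commuting, which starts outside $G_F$ and ends outside $G_{F'}$. Hence $\pi(g)\notin G_FG_{F'}$. If the two labels commuted, then $g$ would lie in the product of the centralizers of the two letters, a contradiction.

\emph{The signed counts are nonzero.} Consider the subpath strictly between the edges chosen for $a_{i-1}$ and $a_{i+1}$. If the $i$th witness is a new letter, then by ($*$) it occurs there only inside its block. If it is the letter $v$ of a cone, then all other powers of $v$ on the subpath are even, so the count for $a_i$ is odd. This proves \eqref{e:chain}.
\end{proof}

\section{Separating sets}\label{s:sep}

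In this section and the next, $\Gamma$ is reduced, $A=A_\Gamma$ and $\Lambda=\Gamma_\oslash$. We fix a finitely generated one-ended subgroup $H\le A$ which contains no $\zz^2$. For $Y\subseteq\Lambda^e$ put
\[G_Y=\phi(\Pc(Y)),\qquad H_Y=H\cap G_Y.\]

\begin{Prop}\label{p:sep}
There is an induced subgraph $\Delta$ of $\Lambda^e$ with the following properties.
\begin{enumerate}
\item For $Y\subseteq\Delta$, the group $G_Y$ is the direct product of the $G_F$ over the factors $F$ of $Y$.
\item $H_\Delta=H$.
\item If $S\subseteq\Delta$ and $\Delta-S$ is disconnected, then $H_S\ne1$.
\end{enumerate}
\end{Prop}

\subsection{Comparing $A$ with the RAAG}

\begin{lemma}\label{l:lift}
There is a map $\lambda$ from the conjugates in $A$ of the vertices of $\Lambda$ to $\Lambda^e$, such that $\phi\lambda$ is the identity and $\lambda$ preserves commutation. For each large edge $st$, it sends the lines of each $D_y$ into one conjugate of $\langle s,t\rangle$.
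\end{lemma}

\begin{proof}
It suffices to lift from $A$ to $A_{\Gamma'}$ and repeat. The group $A_{\Gamma'}$ splits as in \eqref{e:split}, with $D$ replaced by $F(s,t)\times\langle z_e\rangle$. Lift $\cT_e$ into its tree, working outwards from one vertex. At each slab, choose the lifts so that edges differing by a power of the center lift to edges differing by the same power. The stabilizer of each side lifts isomorphically, and the conjugate of $z_e$ at a slab lifts to the corresponding one.

The stabilizers of two sides adjacent to $y$ meet in $C_y$ or in a common edge group, and the lifts agree there. So the lift is well defined on the union of the side stabilizers. This union contains all conjugates of the vertices other than $z_e$. Two commuting elements of our domain fix a common vertex. If it is a slab, then either one of them is its conjugate of $z_e$, or both lie in one edge group. In every case their lifts commute. The last assertion persists at later steps, because each dihedral subgroup, or its replacement, lies in a side of each other splitting.
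\end{proof}

\begin{lemma}\label{l:direct}
Let $X\subseteq\Lambda$. Suppose there is no large edge $e=st$ for which both $\{s,t\}$ and $\{z_e\}$ are factors of $X$. Then $G_X$ is the direct product of the $G_F$ over its factors.
\end{lemma}

\begin{proof}
We first show that $\langle s\rangle\cap G_{N(s)}=1$ for $s\in V$, by induction on the number of large edges. This follows from \cite{lek} if $s$ is on no large edge. Otherwise take $e=st$. The subgroup $G_{N(s)-z_e}$ of $A_{V_1}$ meets $\langle s\rangle\times A_C$ in $A_C$, by induction. So does $\langle z_e\rangle\times A_C$. By the normal form in \eqref{e:split}, so does the group $G_{N(s)}$ which they generate.

We may therefore split off the factors $\{s\}$ with $s\in V$. If one of the remaining factors contains $z_e$, then the others lie in $\{s,t,z_e\}^\perp$. So replacing each $z_e$ by the ends of $e$ gives disjoint commuting subsets of $V$, and \cite{lek} applies.
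\end{proof}

\subsection{Convex subgraphs}
Consider the Cayley graph of $A$ with respect to the vertices of $\Lambda$. A \emph{dihedral coset} is a coset of some $D$ with all its edges of types $s,t,z_e$. Call a connected subgraph $\mathcal X$ \emph{convex} if the following hold.
\begin{enumerate}
\item[(i)] If two of its edges at a vertex have types adjacent in $\Lambda$, then it contains the square they span.
\item[(ii)] If two of its edges at a vertex have types $s,t$ for a large edge $st$, then it contains their dihedral coset.
\end{enumerate}
We make $\mathcal X$ into a $2$-complex by filling its squares and coning off the dihedral cosets it contains.

\begin{lemma}\label{l:convex}
A convex subgraph is simply connected. It meets each edge coset and each vertex coset of $\cT_e$ in a connected subgraph.
\end{lemma}

\begin{proof}
We induct on the number of large edges, using only that $\Gamma$ is thin and $\Lambda$ has no hole. Without large edges, $\mathcal X$ spans a locally convex subcomplex of a CAT(0) cube complex. In general, we claim that a path $w$ in $\mathcal X$, lying in one vertex coset and with its ends in one edge coset, can be homotoped in $\mathcal X$ into that edge coset.

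In a slab, use squares to write $w$ as a path in $D$ followed by a path in $A_C$. If the first path uses both $s$ and $t$, then $\mathcal X$ contains its dihedral coset. Otherwise it lies in a coset of $\langle s,z_e\rangle$ or $\langle t,z_e\rangle$. The claim follows in both cases.

In a side, say $A_{V_1}$, we use a version of the coning trick of \cite{js}. Add a generator $q$ commuting with $C\cup\{s\}$. The resulting group is defined by a subgraph of $\Gamma'$, so induction applies. Pull back the component of $w$ in the side under the map killing $q$. This gives a convex subgraph containing the loop $wqw^{-1}q^{-1}$. By simple connectivity, the two edges of type $q$ in this loop are dual to the same hyperplane. That hyperplane gives a path in the edge coset with the same ends as $w$. The two paths are homotopic by induction.

By the claim, each path is homotopic to one which does not backtrack in $\cT_e$. Loops in vertex cosets contract by induction, and the lemma follows.
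\end{proof}

Since $H$ is one-ended, every edge of a minimal $H$-tree has nontrivial stabilizer. Let $\cT_e^H$ be the minimal $H$-invariant subtree of $\cT_e$, or a fixed vertex if $H$ is elliptic. Call a slab $y$ \emph{good} if $H\cap C_y\ne1$.

\begin{lemma}\label{l:euler}
If a slab $y$ of $\cT_e^H$ is not good, then all edges of $\cT_e^H$ at $y$ have the same line.
\end{lemma}

\begin{proof}
The stabilizer $J$ of $y$ in $H$ embeds in $D_y$, and the edge groups become nontrivial groups of powers of lines. If two lines occur, then $J$ is nonabelian. As $J$ contains no $\zz^2$, it misses the center. So $J$ is the fundamental group of a surface covering the orbifold of Section \ref{ss:large}, and the edge groups lie in cusp subgroups.

The group $J$ does not split freely relative to the edge groups, since $H$ is one-ended. Hence the surface has finite area, and each cusp contains an edge group. The homomorphism $D\to\zz$ sending $s$ and $t$ to $1$ is then positive on every positively oriented loop around a cusp. This is impossible, as these loops sum to zero in $H_1(J)$.
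\end{proof}

The next lemma plays the role of the essential core of Caprace and Sageev \cite{cs}. A \emph{hyperplane} of $\mathcal X$ is a class of edges under the relation of being opposite in a square of $\mathcal X$. Call a slab $y$ \emph{rich} if at least two lines of $D_y$ occur as labels in $\mathcal X$.

\begin{lemma}\label{l:core}
There is an $H$-invariant convex subgraph $\mathcal X$ such that
\begin{enumerate}
\item every rich slab is good and meets $\mathcal X$, and
\item every label of $\mathcal X$ is the label of a hyperplane with nontrivial stabilizer in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the whole Cayley graph and treat the large edges in turn. For $e$, keep only what lies in the following cosets: the sides of $\cT_e^H$, its good slabs, and, in each of its other slabs, the coset of $\langle s,z_e\rangle\times A_C$ or $\langle t,z_e\rangle\times A_C$ provided by Lemma \ref{l:euler}. If $H$ is elliptic, choose the fixed vertex to meet the current subgraph; if it is a slab, it is good because $H$ does not embed in $D$.

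Conditions (i) and (ii) are preserved. So is connectedness, by Lemma \ref{l:convex} and the description of paths in a slab given in its proof. Now (1) holds. Indeed, an edge whose label is a line of $D_y$ lies in a vertex coset fixed by that line. Two different lines therefore force $y$ to be a good slab of $\cT_e^H$. Every $H$-invariant connected subgraph meets such a slab, so (1) survives further restrictions.

Call a label \emph{free} if it does not occur in a dihedral coset contained in the present subgraph. The hyperplanes with free labels and a fixed type are disjoint and separating, so they are dual to an $H$-tree. For each type in turn, restrict to the part lying over the minimal subtree or a fixed vertex. The result $\mathcal X$ is convex. Each remaining free label belongs to an edge of one of these minimal subtrees. It therefore also belongs to an edge of the minimal subtree of the corresponding tree for $\mathcal X$. This gives (2) for free labels.

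Any other label occurred in a dihedral coset in a rich slab $y$. By Lemma \ref{l:convex} and (i), every vertex of the subgraph in $y$ lay on a parallel copy of this coset. No copy was cut, and $\mathcal X$ still meets $y$, so $\mathcal X$ contains one of them. Moreover $\mathcal X$ meets each coset of $A_C$ in a connected subgraph. Hence $H\cap C_y$ preserves each hyperplane through this copy.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sep}]
Take the labels of $\mathcal X$, omit the central generators of the groups $D_y$ at rich slabs, and let $\Delta$ be the image of the remaining labels under $\lambda$. Two lines of a rich slab give a set $Y\subseteq\Delta$ with $G_Y=D_y$. So all labels lie in $G_\Delta$, and (2) follows. If a set $Y\subseteq\Delta$ had factors of types $\{s,t\}$ and $\{z_e\}$, the second would be the central generator at a rich slab. Thus Lemma \ref{l:direct} gives (1).

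For (3), write $\Delta-S$ as the union of two nonempty sets which are apart. Give them colors $1$ and $2$, and give $S$ color $0$. Color the edges of $\mathcal X$ by their labels.

Suppose first that the lines of some rich slab $y$ have both colors $1$ and $2$. A label in a coset of $A_C$ in $y$ commutes with these lines. So it lies in $\phi(S)$, or it is an omitted central generator whose lines lie in $\phi(S)$. As $\mathcal X$ meets such a coset in a nonempty connected subgraph, $1\ne H\cap C_y\le H_S$.

Otherwise, give each omitted central generator the nonzero color of its lines, or color $0$ if they all have color $0$. All labels of color $0$ lie in $G_S$, and no $2$-cell has both colors $1$ and $2$. Let $\mathcal X_1$ and $\mathcal X_2$ be the subcomplexes avoiding colors $2$ and $1$ respectively. They cover $\mathcal X$, which is simply connected. So their components are the vertices of a tree, whose edges are the components of $\mathcal X_1\cap\mathcal X_2$.

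Choose a hyperplane of each nonzero color with infinite stabilizer. Their carriers lie in different vertices of this tree, so some component $\mathcal R$ of $\mathcal X_1\cap\mathcal X_2$ lies between them. Take a connected $H$-cocompact subgraph of $\mathcal X$ meeting both carriers. It is one-ended and meets each carrier in an infinite set, so it has infinitely many vertices in $\mathcal R$. Two of these are $x$ and $hx$ with $1\ne h\in H$. A path between them in $\mathcal R$ writes $h$ as a product of labels of color $0$ and their inverses. Hence $h\in H_S$.
\end{proof}

\section{From subgroups to schemes}\label{s:find}

We keep the notation of Section \ref{s:sep}.

\begin{Theorem}\label{t:find}
If $\Lambda$ is weakly chordal, then it has a scheme.
\end{Theorem}

Until Section \ref{ss:types}, all sets, neighborhoods and components are taken in $\Delta$. Call $Y$ \emph{closed} if $Y=\Delta\cap\Pc(Y)$. Strict chains of nonempty closed sets have at most $n$ terms. Factors of closed sets are closed, and so is $Y^*$ when $Y$ is closed. By Lemma \ref{l:hay}, if $E$ is connected and $N(E)$ is seen by a connected set apart from $E$, then $N(E)$ is closed.

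\subsection{Cores}
Suppose $H_Y\neq1$. A factor $F$ of $Y$ is \emph{faithful} if the projection $H_Y\to G_F$ is injective. The \emph{core} of $Y$ is the union of its faithful factors. The \emph{weight} $\mu(Y)$ is the sum, over these factors, of $n+1$ minus the size of the type of $F$. It is at most $n^2$.

\begin{lemma}\label{l:weight}
Let $Y'\subseteq Y$ with $H_{Y'}\ne1$, and let $W$ be the core of $Y$.
\begin{enumerate}
\item $W$ is nonempty, and each factor of $W$ contains a faithful factor of $Y'$.
\item Every set between $W$ and $W^*$ has core $W$.
\item If $Y$ and $Y'$ are closed, then $\mu(Y')\ge\mu(Y)$, with equality only if their cores agree.
\end{enumerate}
\end{lemma}

\begin{proof}
In a torsion-free group without $\zz^2$, any two nontrivial normal subgroups meet nontrivially. So a subgroup of $H$ which embeds in a finite direct product embeds in one of the factors. This gives (1), and (3) follows.

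The group $H_W$ is the intersection of the kernels of the noninjective projections, so it is nontrivial. If $W\subseteq Y''\subseteq W^*$, then $H_W$ is normal in $H_{Y''}$. It projects injectively to each factor of $W$ and trivially to the other factors of $Y''$. This gives (2).
\end{proof}

\subsection{Cells and hubs}
A \emph{cell} is a closed set $\Omega$ such that each nonabelian factor of $\Omega$ is seen by a component of $\Delta-\Omega$, while no component sees all of $\Omega$. Cells are modeled on the potential maximal cliques of Bouchitt\'e and Todinca \cite{bt}. Since $H$ is not abelian, $\Delta$ is not a cell. Applying Proposition \ref{p:sep}(3) to the neighborhood of a component shows that $H_\Omega\ne1$.

\begin{lemma}\label{l:grow}
Let $B\subseteq U^\perp$, and call the components of $\Delta-(U\cup B)$ exits. Suppose that, for each exit $E$, the set $N(E)\cap U$ is seen by a connected set apart from $E$. Let $L\subseteq U$ be a closed set whose nonabelian factors are seen by exits. Then there is a closed set $Y$ with $L\subseteq Y\subseteq U$ such that
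\begin{itemize}
\item each nonabelian factor of $Y$ is seen by a component of $\Delta-(Y\cup B)$, and
\item no such component both meets $U$ and sees $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a closed set $Y$ between $L$ and $U$, maximal subject to the following condition: each nonabelian factor of $Y$ is seen by an exit, or by a component which does not see all of $Y$. Suppose that a component $D$ meets $U$ and sees $Y$.

Call a connected set $Q\subseteq D$ \emph{saturated} if it meets $U$ and contains every exit that it meets or is adjacent to. If such a $Q$ sees a factor $F$ of $Y$, then it contains a vertex dominating $F$. Indeed, for nonabelian $F$, the exit or component chosen to see $F$ is either an exit inside $Q$ or apart from $Q$. Lemma \ref{l:hay} applies in both cases.

So seeing $Y$ is witnessed by finitely many vertices. By Zorn's lemma there is a maximal saturated $Q$ which does not see $Y$, unless every saturated set sees $Y$. In the first case put $P=N(Q)\cap D$, a nonempty subset of $U$. In the second, let $Q=\emptyset$ and let $P$ be one vertex of $U\cap D$.

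For $p\in P$, the union of $Q$, $p$ and the exits adjacent to $p$ sees $Y$. So each factor of $Y$ not seen by $Q$ is dominated by $p$, or by a vertex in an exit adjacent to $p$. Therefore each nonadjacent pair in $Y\cup P$ is seen by $Q$, by an exit in $D-Q$, or by a component other than $D$. These sets are pairwise apart.

Let $F$ be a nonabelian factor of $Y\cup P$ which meets $P$. If $Q\ne\emptyset$, fix $x\in Y$ not seen by $Q$. Choose a finite irreducible $F_0\subseteq F$ with the same closure, which meets $P$ and contains $x$ if $x\in F$. By Lemma \ref{l:helly}, $F_0$ is seen by $Q$ or by an exit in $D-Q$. In the first case $x$ dominates $F$. In both cases, Lemma \ref{l:hay} shows that $\Delta\cap\Pc(F)$ lies in $U$ and is seen by the same set. Its vertices outside $Y\cup P$ lie in $D-N[Q]$.

Add these vertices to $Y\cup P$ for all $F$. We obtain a larger closed set. The set $Q$, if nonempty, is a complementary component which does not see $x$, and the components other than $D$ do not see $P$. This contradicts maximality.
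\end{proof}

Taking $U=\Delta$ and $B=L=\emptyset$ shows that cells exist.

A \emph{hub} is a closed set $Z=W^*$ with core $W$, such that each factor of $W$ is seen by a component of $\Delta-Z$, and no component sees all of $Z$. We call these components the \emph{exits} of $Z$. By Proposition \ref{p:sep}(3) and Lemma \ref{l:weight}(1), the neighborhood of each exit meets every factor of $W$.

\begin{lemma}\label{l:hub}
Let $\Omega$ be a cell with core $W$. Let $L\subseteq\Omega$ be a closed set whose nonabelian factors are seen by connected sets disjoint from $W^*$. If no cell between $L$ and $W^*$ has larger weight than $\Omega$, then $W^*$ is a hub.
\end{lemma}

\begin{proof}
Put $Z=W^*$. As $\Omega\subseteq Z$, no exit of $Z$ sees all of $Z$. Suppose that a nonabelian factor $U$ of $W$ is seen by no exit, and put $B=Z-U$. Some component $D$ of $\Delta-\Omega$ sees $U$. It is not an exit, so it contains a vertex $q\in B$. Also $D$ fails to see some $x\in\Omega-U\subseteq B$. An exit adjacent to $q$ lies in $D$, so every exit is apart from $q$ or from $x$.

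Thus Lemma \ref{l:grow} applies to $U$, $B$ and $L\cap U$. It gives a set $Y$, and $Y\ne U$ because no exit sees $U$. Any component meeting $U-Y$ sees $B$, so $Y\cup B$ is a cell between $L$ and $Z$. Its core is not $W$. By Lemma \ref{l:weight}, its weight exceeds $\mu(Z)=\mu(\Omega)$, a contradiction.

So exits see all nonabelian factors of $W$. If $Z=\Delta$, then all factors of $W$ are single vertices and $H$ is cyclic, which is false. Hence there is an exit. Its neighborhood meets every factor of $W$, so it sees those which are single vertices.
\end{proof}

\begin{lemma}\label{l:step}
Let $D$ be connected, and let $L\subseteq N(D)$ be a closed set whose nonabelian factors are seen by connected sets apart from $D$. There is a cell $\Omega$ with $L\subseteq\Omega\subseteq N[D]$ whose core $W$ satisfies one of the following.
\begin{enumerate}
\item $W\subseteq N(D)$, and a vertex of $D$ dominates $W$.
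\item $W$ meets $D$, and $W^*$ is a hub contained in $N[D]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:grow} with $U=N[D]$ and $B=\emptyset$. The resulting set meets $D$, since otherwise the component containing $D$ would see it. So it is a cell. For the same reason, every cell in $N[D]$ meets $D$. Choose a cell between $L$ and $N[D]$ of maximal weight. If its core misses $D$, we have (1). Otherwise $W^*\subseteq N[D]$, and Lemma \ref{l:hub} gives (2).
\end{proof}

A hub is \emph{terminal} if no exit sees its whole core.

\begin{lemma}\label{l:flow}
Let $Z=W^*$ be a hub, and let $D$ be an exit which sees $W$. There is a hub $Z'$ of smaller weight, with $W\subseteq Z'\subseteq N[D]$, whose core meets $D$. Given another exit $E$ of $Z$, we can arrange that $E$ lies in an exit $E'$ of $Z'$ which is apart from $D$.
\end{lemma}

\begin{proof}
Let $E'$ be the component of $\Delta-N[D]$ containing $E$, and put $L=W\cup N(E')$. If no $E$ is given, put $L=W$. This set is closed. The factors of $W$ are seen by any vertex of $Z-N(D)$, and the other factors of $L$ are seen by $E'$. So Lemma \ref{l:step} gives a cell $\Omega$ with core $W'$.

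In case (1) of that lemma, $\Omega\cap N(D)$ has core $W'$ and also core $W$, by Lemma \ref{l:weight}(2). Then a vertex of $D$ lies in $W^\perp\subseteq Z$, which is absurd. So we are in case (2). Since $W\subseteq\Omega$ and $W'\ne W$, the weight has decreased. Finally, $E'$ is an exit of $Z'=(W')^*$ because $N(E')\subseteq L\subseteq Z'$.
\end{proof}

A cell of maximal weight gives a hub by Lemma \ref{l:hub}. Thus terminal hubs exist.

Let $Z$ be a terminal hub and $E$ an exit. Choose an exit $D$ which sees all the factors of the core that $E$ sees, and as many others as possible. Let $T'$ be a factor of the core not seen by $D$, and let $D'$ be an exit which sees it. By maximality, some factor $T$ of the core is seen by $D$ and not by $D'$. Both $T$ and $T'$ are nonabelian, since each has a proper nonempty intersection with the neighborhood of an exit. We call $(Z,T,T',D,D')$ a \emph{node chosen from} $E$. Note that $E$ does not see $T'$.

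\subsection{Links}
We now construct the links of a node, with subsets of $\Delta$ in place of subsets of $\Lambda$. The front link will use $D'$, and the back link will use $D$. Consider one of them, with carrier $U$ and guard $U'$. Let $C$ be the chosen exit which sees $U$, and call it the \emph{far set} of the link. Put $S=N(C)$.

A vertex of $U'-S$ together with the other chosen exit is a connected set, apart from $C$, which sees $S$. So $S$ is closed, and $S=N(E_0)$ for a component $E_0$ of $\Delta-N[C]$. By Lemma \ref{l:weight}(1), the core $W_0$ of $S$ contains $U$ and meets $U'$.

If some $v\in C$ dominates $U\cup\{r\}$ with $r\in W_0\cap U'$, we make the link a cone with this content and vertex. Assume from now on that there is no such $v$.

Apply Lemma \ref{l:step} to $C$ and $S$. In its first case the core would be $W_0$, and we would have a cone. So we obtain a hub $W_1^*$ between $S$ and $N[C]$, which has $E_0$ as an exit. Now apply Lemma \ref{l:flow} repeatedly, always following the exit containing $E_0$. We obtain hubs $W_1^*,\dots,W_k^*$ with $k\le n^2$, the last one terminal. The target of the link is a node $(W_k^*,T,T',D,D')$ chosen from the exit containing $E_0$.

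At each stage, an exit other than the one containing $E_0$ is disjoint from $S=N(E_0)$. So it lies in $C$ as soon as it sees a vertex of $C$. Inductively, every hub lies in $N[C]$ and every $W_j$ with $j\ge1$ meets $C$. The set $T'$ meets $C$ as well: it has a vertex not seen by the exit containing $E_0$, and this vertex is not in $S$. Hence
\begin{equation}\label{e:nest}
D'\subseteq C.
\end{equation}
Also $W_{j-1}\subseteq W_j^*$, and each factor of $W_j$ contains a factor of $W_{j-1}$.

Suppose first that $T=U$. Then $U$ is a factor of every $W_j$. Fix $r\in W_0\cap U'$. A vertex of $W_j\cap C$ dominates $U$, so it is not adjacent to $r$. By induction on $j$, the vertex $r$ lies in every factor of $W_j$ which meets $C$. In particular $r\in T'$. We make the link a match with content $U\cup\{r\}$.

Suppose now that $T\ne U$. We make the link a tower with content $W_0$, and replace $W_k$ by $T\cup T'$. If some $W_j$ with $0<j<k$ has a factor with one vertex, then $H_{W_j^*}$ is cyclic. In that case every factor of $W_j^*$ meeting $W_{j-1}$ is faithful, so $W_{j-1}\subseteq W_j$. We can therefore delete these $W_j$ from the list. In each remaining $W_j$ we mark a factor which meets $C$, taking $T'$ in the last. Since $T'$ meets $C$, we have $U\ne T'$. So $U$ is not a factor of the last set.

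Starting from one ordinary node and repeating this construction, we obtain a tree of nodes and links. Every mark of a link meets its far set, and by \eqref{e:nest} far sets decrease along rays.

It remains to choose anchors. Let $e_1,\dots,e_{N+1}$ begin a ray, with far sets $C_i$ and $S_i=N(C_i)$. For $i\le N$ choose $v_i\in T'_{y_i}\cap C_i$. Then $v_i\in S_{i+1}$, while $v_i$ is not in the closed set $S_i$. There is no strict chain of $N$ nontrivial parabolic subgroups. So some $v=v_i$ is not in $S_l$, where $i+1<l\le N+1$. Since $v\notin C_{i+1}\supseteq C_l$, we have
\[v\in C_1,\qquad v\notin N[C_{N+1}].\]

The carrier of $e_{i+1}$ contains $v$. Following it along that link, it ends up in some $W_j^\perp$, or in $T_{y_{i+1}}$, or in the next carrier. The last alternative cannot continue up to $e_l$. So, at one of $e_2,\dots,e_N$, the vertex $v$ lies in a nonabelian factor of some $W_j^\perp$ or in the set $T$ of the target. This is the anchor of $e_1$.

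\subsection{Passing to types}\label{ss:types}

\begin{proof}[Proof of Theorem \ref{t:find}]
Replace the sets $T,T',K,W_j$, the marks and the cone vertices by their types. An anchor in $W_j^\perp$ is replaced by the factor of the corresponding station which contains its type. By \eqref{e:par}, all the requirements on links are preserved.

Consider a pair $F,F'$ occurring in (S1), (S2) or (S3). The corresponding parabolic subgroups contain distinct nonadjacent vertices of $\Delta$, for the following reasons.
\begin{itemize}
\item Every beacon of a link meets its far set $C$, while the guard has a vertex outside $N[C]$.
\item The far sets of the two links at a node are apart.
\item The anchor of $e_1$ contains a vertex outside $N[C_{N+1}]$.
\end{itemize}

Write these subgroups as $gR_Fg^{-1}$ and $g'R_{F'}(g')^{-1}$. Along a ray we pass through the sets $T\cup T'$, $K$, $W_j$ and perhaps a cone vertex. For each two consecutive sets, with types $X$ and $X'$, one closure normalizes the other. By \eqref{e:par}, their conjugating elements differ by an element of $R_{X^*}R_{(X')^*}$. For $X=K$ or $W_j$ we have $R_{X^*}=R_{X^\perp}R_X$, and $R_X$ can be absorbed in the next term along the ray. The terms at the two ends normalize $R_F$ and $R_{F'}$. So we may assume that $g^{-1}g'$ is a word whose letters come, in order, from the stations strictly between $F$ and $F'$.

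Call a letter of this word \emph{reachable} if it ends a sequence which starts in $F$, continues through earlier letters in order, and has consecutive terms not commuting. The other letters commute with $F$ and with all earlier reachable letters, so they can be moved to the front. If $F$ and $F'$ were not joined, then $F$ and all reachable letters would commute with $F'$. The two parabolic subgroups would then commute, a contradiction. Thus (S1)--(S3) hold.
\end{proof}

\section{Proofs of the main results}\label{s:app}

\begin{proof}[Proof of Theorem \ref{t:main}]
The implication $(1)\Rightarrow(2)$ is clear. Given (2), the theorems of Grushko and Stallings provide a finitely generated one-ended subgroup without $\zz^2$, since $A_\Gamma$ is torsion-free. Then (3) follows from Theorem \ref{t:find} and Lemma \ref{l:finite}. The implication $(3)\Rightarrow(4)$ is Theorem \ref{t:surf} together with \cite{sds,kim1}. Finally, $(4)\Rightarrow(1)$ holds because $R_{\Gamma_\oslash}$ embeds in $A_\Gamma$ \cite{js}.
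\end{proof}

\begin{proof}[Proofs of Theorems \ref{t:dich} and \ref{t:alg} and of Corollary \ref{c:hyp}]
Apply Proposition \ref{p:reduce}. If it finds no surface subgroup, apply Theorem \ref{t:main} to the reduced graph. Condition (3) is decidable by Lemma \ref{l:finite}. The corollary follows because hyperbolic groups are finitely generated and contain no $\zz^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:two}]
In the $2$-dimensional case, a triangle has at most one edge labeled $2$, so it gives a surface subgroup. Suppose there are no triangles. A hole, or a cycle containing a large edge, gives a hole in $\Gamma_\oslash$.

If there is neither, then every large edge is a cut edge. The twists in Proposition \ref{p:reduce} preserve the $2$-connected blocks of $\Gamma$. So the resulting graph $\Gamma_\oslash$ has no triangles and no holes, that is, it is chordal bipartite. Its RAAG has no surface subgroup by \cite[Cor 5.2]{kim2}, and Theorem \ref{t:main} applies.
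\end{proof}

\section{Questions}

Our algorithm is an exhaustive search, and we make no claim about its efficiency.

\begin{Question}
Can one decide in polynomial time whether an Artin group has a surface subgroup?
\end{Question}

Gordon, Long and Reid showed that a hyperbolic Coxeter group is virtually free or has a surface subgroup \cite{glr}. It is natural to ask for the counterpart of Theorem \ref{t:dich}.

\begin{Question}
If a Coxeter group has no surface subgroup, is each of its finitely generated subgroups without $\zz^2$ virtually free?
\end{Question}

\end{document}
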